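\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\E{\operatorname{\textsf{E}}}
\def\aff{\operatorname{aff}}
\def\lin{\operatorname{lin}}
\def\inte{\operatorname{int}}
\def\supp{\operatorname{supp}}
\def\Tor{\operatorname{Tor}}
\def\Sym{\operatorname{Sym}}
\def\HCN{\operatorname{HCN}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\kk{{\Bbbk}}
\def\cC{{\mathcal C}}
\def\cG{{\mathcal G}}
\def\cZ{{\mathcal Z}}
\def\fc{{\mathfrak c}}
\def\Ho{{\mathrm H}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Linear syzygies and long edges]{Linear syzygies of lattice polytopes\\ with long edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

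\begin{abstract}
We prove that a lattice $d$-polytope has Green's property $N_p$, over every field, as soon as its edges have lattice length at least $p+64(d+1)\lceil\ln(2d+2)\rceil$. This is a numerical criterion for linear syzygies on arbitrary projective toric varieties. It is optimal, simultaneously in $d$ and $p$, up to a factor $O(\log d)$. The case $p=0$ lowers Gubeladze's quadratic bound for normality to an almost linear one. The proof combines a homological extension of convex normality with a random choice of bases of edge vectors.
\end{abstract}

\maketitle

\section{Syzygies of lattice polytopes}\label{intro}

Let $P\subset\RR^d$ be a lattice polytope of dimension $d\ge1$, and let $\E(P)$ be the smallest lattice length of an edge of $P$. For a field $\kk$ put
$$
R=\bigoplus_{m\ge0}\kk[mP\cap\ZZ^d],\qquad V=R_1,\qquad S=\Sym V,
$$
where $\kk[A]$ is the vector space with basis $A$ and the product in $R$ comes from the addition of lattice points.

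\begin{definition}\label{Np}
For an integer $p\ge0$, the polytope $P$ has \emph{property $N_p$} over $\kk$ if $\Tor^S_a(R,\kk)_{a+m}=0$ for all $a\le p$ and $m\ge2$.
\end{definition}

Thus $N_0$ says that $R$ is generated in degree one, i.~e., that $P$ is integrally closed. Property $N_1$ adds that the toric ideal of $P$ is generated by quadrics, $N_2$ that the relations between the quadrics are generated by linear ones, and so on. Geometrically, $R$ is the section ring of an ample line bundle $\mathcal L$ on a projective toric variety, and $\E(P)$ is the least degree of $\mathcal L$ on an invariant curve.

The model result is Green's theorem \cite{green}: on a smooth curve of genus $g$, every line bundle of degree $\ge p+2g+1$ has property $N_p$. Its hypothesis is numerical, and each further step of the resolution costs one unit of degree. There is an equally satisfactory answer for lattice polygons \cite{schenck}. In higher dimensions the general criteria are of a different kind: they ask that the bundle contain a high power of another ample bundle \cite{EL,BL}. For polytopes this means dilation. The multiple $cP$ is integrally closed for $c\ge d-1$ \cite{EW,BGT}, it has a Koszul algebra for $c\ge d$ \cite{BGT}, and Hering, Schenck, and Smith \cite{HSS} showed that in characteristic zero it has property $N_p$ for $c\ge p+d-1$.

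Having long edges is much weaker than being a dilate. A simplex with coprime edge lengths, however large, is not a Minkowski sum of two smaller lattice polytopes. Even for $N_0$, the sufficiency of long edges was only a conjecture at the 2007 Oberwolfach workshop on projective normality \cite[p.~2310]{mfo}, where it was posed for simple polytopes. Gubeladze \cite{gub} proved it for all lattice polytopes, under the hypothesis $\E(P)\ge4d(d+1)$, and Haase and Hofmann \cite{HH} relaxed this to $\E(P)\ge2d(d+1)$. Two questions arise. Do long edges control the whole linear part of the resolution? And must they really be so much longer than the dilation factors above? Our main result answers both.

\begin{theorem}\label{main}
Let $P$ be a lattice polytope of dimension $d$, and let $p\ge0$. If
$$
\E(P)\ \ge\ p+64(d+1)\lceil\ln(2d+2)\rceil,
$$
then $P$ has property $N_p$ over every field.
\end{theorem}

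Any such bound has to grow at least linearly in each variable. There are lattice $d$-simplices whose $(d-2)$nd multiples are not integrally closed; see \cite[Sect.~4]{HSS}. Also, for $d\ge2$ and $c\ge3$, the $c$th multiple of a unimodular $d$-simplex fails $N_{3c-2}$ in characteristic zero \cite{OP}. So the optimal threshold lies between a constant multiple of $p+d$ and $p+O(d\log d)$.

In geometric terms, let $X$ be any $d$-dimensional projective toric variety and let $n$ be the bound in the theorem. Every line bundle of degree $\ge n$ on all invariant curves of $X$ has property $N_p$. In particular, so does the tensor product of any $n$ ample line bundles, which need not be related to each other.

The conjecture in \cite{mfo} also had a sharper form, reproduced in \cite[Sect.~1]{gub}, in which the dimension does not appear. Call the \emph{height} of a point of a simplicial rational cone the sum of its coordinates with respect to the primitive generators of the rays. It was proposed that a simple lattice polytope is normal whenever its edges have lattice length at least the largest height of a Hilbert basis element of a corner cone. The following complement shows that these heights cannot replace the dimension in Theorem \ref{main}.

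\begin{proposition}\label{example}
For every odd $n\ge3$ there is a non-normal lattice simplex of dimension $4n-1$ whose edges have lattice length $n$ and whose corner cones have Hilbert bases of height $\le2$.
\end{proposition}

The parity obstruction behind this is not new. It was used by Cox, Haase, Hibi, and Higashitani \cite[Example 2.3]{CHHH} to compare different dilates of a simplex, and we only record its consequence for the conjecture.

\medskip Here is how Theorem \ref{main} is proved. Gubeladze's convex normality asks that a multiple of $P$ be covered by lattice translates of a smaller multiple. In Section \ref{hcn} we express it as the exactness of the first of a sequence of complexes, whose later members govern the syzygies. To pass from one complex to the next at the cost of one unit of edge length, we need a cover in which the translates through a given point are joined to each other by single steps along edges of $P$. Such steps are supplied by parallelepipeds spanned by edge vectors, as in \cite{gub}. However, if all the vectors are taken at one vertex, then making room for the parallelepiped costs order $d^2$. We take them at many different vertices, and Section \ref{light} shows that a random choice needs room only of order $d\log d$. In Section \ref{covers} the local choices are assembled by means of a map of degree one. Section \ref{recursion} contains the inductive step.

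\subsection{Notation and terminology}\label{notation}
We fix $P$ and $\kk$ and put
$$
\ell=\E(P),\qquad H=\ell^{-1}P,\qquad \kappa=\lceil\ln(2d+2)\rceil,\qquad D=64\kappa(d+1).
$$
All edges of $H$ have lattice length $\ge1$. Faces are nonempty, and $H$ is a face of itself. For a face $G$, the linear space parallel to $\aff(G)$ is $\lin(G)$. Translates are by arbitrary real vectors, and a translate of $0H$ is a point.

An \emph{arrow} is a pair $\alpha=(v_\alpha,u_\alpha)$, where $v_\alpha$ is a vertex of $H$ and $u_\alpha$ is the primitive integer vector along an edge leaving $v_\alpha$. Note that $v_\alpha+u_\alpha\in H$. We say that $\alpha$ \emph{starts} at $v_\alpha$, and that it is an arrow \emph{of} the face $G$ if the edge lies in $G$. A \emph{basis of $G$} is a set of $\dim G$ arrows of $G$ whose vectors $u_\alpha$ span $\lin(G)$. The arrows of a basis may start at different vertices. For a list $E$ of arrows, $\ZZ E$ is the group generated by the $u_\alpha$, $\alpha\in E$. The concatenation of two lists is $E+E'$.

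For $x\in\RR^d$ let $\hat x=(x,1)\in\RR^{d+1}$. For $a,b\in\RR^{d+1}$ we write $a\preceq b$ if $b-a$ lies in the cone over $H\times\{1\}$. The \emph{weight} of an arrow, and of a list of arrows, is
$$
g(\alpha)=(2v_\alpha+u_\alpha,\,2)\succeq0,\qquad g(E)=\sum_{\alpha\in E}g(\alpha).
$$

\section{Higher convex normality}\label{hcn}

Let $j\ge0$. Consider the symbols
$$
e=[y_1,\ldots,y_j;z],\qquad y_i\in(P\cap\ZZ^d)\cup\{*\},\quad z\in\ZZ^d.
$$
The \emph{degree} $|e|$ is the number of indices $i$ with $y_i\ne*$. The symbols are the $\kk$-basis of a chain complex $\cC_j$ with differential
$$
\partial e=\sum_{y_i\ne*}(-1)^{\#\{h<i\,:\,y_h\ne*\}}\,[y_1,\ldots,y_{i-1},*,y_{i+1},\ldots,y_j;z+y_i].
$$
The \emph{support} of $e$ is the polytope $\supp(e)=z-(j-|e|)P$. It is contained in the support of every symbol occurring in $\partial e$. Hence, for a polytope $K\subset\RR^d$, the symbols whose supports meet $K$ span a finite dimensional subcomplex $\cC_j(K)$. It lives in degrees $0,\ldots,j$ and increases with $K$. Its space of $j$-cycles, which is also its top homology, is denoted by $\cZ_j(K)$.

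\begin{definition}\label{defhcn}
For a real number $t_0\ge0$, we say that $P$ satisfies $\HCN(j,t_0)$ if, for every real $t\ge0$ and every translate $K$ of $tH$,
\begin{itemize}
\item[(i)] $\Ho_i(\cC_j(K))=0$ for $i\le j-2$, and
\item[(ii)] $\Ho_{j-1}(\cC_j(K))=0$ if $t\ge t_0$.
\end{itemize}
\end{definition}

The condition $\HCN(0,0)$ holds trivially. The condition $\HCN(1,t_0)$ says that $P+tH=(P\cap\ZZ^d)+tH$ for $t\ge t_0$. This is convex normality, in the version for pairs of polytopes from \cite{HH}. In general, $\cC_j$ is a polyhedral form of the $j$th tensor power of the kernel bundle of $\mathcal L$, which is the object of the induction in \cite{HSS}. The use of all real translates is modeled on the use of all twists by $\operatorname{Pic}^0$ on abelian varieties \cite{PP,caucci}.

The symbols with $y_{j+1}=*$ span a subcomplex of $\cC_{j+1}(K)$, isomorphic to $\cC_j(K+P)$. The rule $[y_1,\ldots,y_j,y;z]\mapsto[y_1,\ldots,y_j;z+y]$ identifies the quotient with $\bigoplus_y\cC_j(K+y)$, shifted by one degree. Here and below $y$ runs over $P\cap\ZZ^d$. We obtain exact sequences
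\begin{multline}\label{les}
\bigoplus_y\Ho_i(\cC_j(K+y))\to\Ho_i(\cC_j(K+P))\\
\to\Ho_i(\cC_{j+1}(K))\to\bigoplus_y\Ho_{i-1}(\cC_j(K+y)),
\end{multline}
in which the first map is induced, up to sign, by the inclusions.

Condition (i) lets us spread a top cycle over the $1$-skeleton of a triangulation. For an oriented edge $\varepsilon$ and a vertex $w$, let $[\varepsilon:w]\in\{0,\pm1\}$ be the incidence number.

\begin{lemma}\label{skeleton}
Assume that $\Ho_i(\cC_j(\{x\}))=0$ for all $x\in\RR^d$ and $i\le j-2$. Let $X$ be a polytope, triangulated so that all the sets $\supp(e)\cap X$ are subcomplexes, and let $c\in\cZ_j(X)$. Then there are $j$-chains $c_w\in\cC_j(\{w\})$ for the vertices $w$, and $(j-1)$-cycles $c_\varepsilon\in\cC_j(\{w\})\cap\cC_j(\{w'\})$ for the edges $\varepsilon=[w,w']$, such that
$$
c=\sum_wc_w,\qquad \partial c_w=\sum_\varepsilon[\varepsilon:w]\,c_\varepsilon.
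$$
\end{lemma}

\begin{proof}
Orient the simplices of the triangulation. For a simplex $\tau$, let $\cC\langle\tau\rangle$ be the span of the symbols whose supports contain $\tau$. It equals $\cC_j(\{x\})$ for every $x$ in the relative interior of $\tau$, and it increases when $\tau$ is replaced by a face. Thus $\bigoplus_\tau\tau\otimes\cC\langle\tau\rangle$ is a double complex. A symbol $e\in\cC_j(X)$ contributes to it the simplicial chain complex of the nonempty convex set $\supp(e)\cap X$. Therefore, adding up the coefficients of the vertices is a quasi-isomorphism from the total complex to $\cC_j(X)$. There are no boundaries in degree $j$ in $\cC_j(X)$, so $c$ is the image of a total cycle $\sum_\tau\tau\otimes c_\tau$ with $\deg c_\tau=j-\dim\tau$.

Let $i$ be the largest dimension of a simplex with $c_\tau\ne0$, and suppose that $i\ge2$. The coefficients of the $i$-simplices are cycles of degree $\le j-2$, so they bound in the respective $\cC\langle\tau\rangle$. Subtracting a total boundary, we remove them without changing the coefficients of the vertices. After finitely many such steps only vertices and edges are left. Up to a common sign, their coefficients are the required chains.
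\end{proof}

\section{Bases of small weight}\label{light}

We first choose a center in each face $G$ of $H$, using an optimal design in the sense of Kiefer and Wolfowitz \cite{KW}.

\begin{lemma}\label{design}
There is a probability measure $\pi_G$, supported on at most $\binom{d+2}2$ vertices of $G$, such that
$$
\varphi(\hat x)^2\le(d+1)\int\varphi(\hat v)^2\,d\pi_G(v)
$$
for all $x\in G$ and all linear forms $\varphi$ on $\RR^{d+1}$.
\end{lemma}

\begin{proof}
Let $k=\dim G$. We work in the $(k+1)$-dimensional span of $G\times\{1\}$. Among the probability measures $\pi$ on the vertices of $G$, choose one maximizing the determinant of $M=\int\hat v\hat v^{\mathsf T}d\pi(v)$. Then $M$ is positive definite. Differentiating towards the point mass at a vertex $x$ gives $\hat x^{\mathsf T}M^{-1}\hat x\le k+1$. By convexity this holds for all $x\in G$, and the Cauchy--Schwarz inequality yields the claim. The matrices $\hat v\hat v^{\mathsf T}$ lie in an affine space of dimension $\binom{k+2}2-1$. So, by Carath\'eodory's theorem, the same $M$ comes from a measure with at most $\binom{k+2}2$ atoms.
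\end{proof}

Fix such measures, and let $o_G\in G$ be the barycenter of $\pi_G$.

The next lemma is the source of the term $d\log d$. It rounds an average of bases to a single basis. The method, random sampling in Lewis position, comes from the theory of subspaces of $L_1$ \cite{lewis,talagrand,CP}. The argument that the sample spans is standard in matroid sampling \cite{karger}.

\begin{lemma}\label{thin}
Let $G\subset G_0\subset\cdots\subset G_r$ be faces of $H$, not necessarily distinct, with $r\le d$. Let $B_0,\ldots,B_r$ be bases of $G$, and let $\lambda_0,\ldots,\lambda_r>0$ have sum $1$. Put
$$
\rho=\sum_{i=0}^r\lambda_i\big(4\kappa\,g(B_i)+24\kappa(d+1)\,\hat o_{G_i}\big).
$$

(a) Every arrow $\alpha$ of $G$ satisfies $g(\alpha)\preceq\rho$.

(b) There is a basis $E\subset B_0\cup\cdots\cup B_r$ of $G$ with $g(E)\preceq\rho$.
\end{lemma}

\begin{proof}
Form a family of nonzero vectors $z_h\succeq0$ with positive coefficients $\nu_h$, by taking for each $i$
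\begin{itemize}
\item the vectors $g(\alpha)$, $\alpha\in B_i$, with coefficient $3\kappa\lambda_i$, and
\item the vectors $\hat v$, for the atoms $v$ of $\pi_{G_i}$, with coefficient $24\kappa(d+1)\lambda_i\pi_{G_i}(v)$.
\end{itemize}
The family has at most $(d+1)\big(d+\binom{d+2}2\big)\le(d+1)^3$ members. Its span $W$ contains every $G_i\times\{1\}$, by Lemma \ref{design}. With $\bar\nu=\sum_h\nu_hz_h$ we have
\begin{equation}\label{rho}
\rho=\bar\nu+\kappa\sum_i\lambda_i\,g(B_i).
\end{equation}

There is a scalar product on $W$, the Lewis position of the family, such that
\begin{equation}\label{lewis}
x=\sum_h\nu_h\frac{\langle x,z_h\rangle}{|z_h|}\,z_h\qquad\text{for all }x\in W.
\end{equation}
Indeed, fix a Euclidean norm $\|\cdot\|$ and maximize $\det T$ over the compact set of endomorphisms $T$ of $W$ with $\sum_h\nu_h\|Tz_h\|\le1$. A maximizer is invertible, and the Lagrange condition says that $\sum_h\nu_h\,Tz_h\otimes Tz_h/\|Tz_h\|$ is a positive multiple of the identity. After rescaling $T$, the norm $|x|=\|Tx\|$ satisfies (\ref{lewis}). An immediate consequence is:
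\begin{equation}\label{criterion}
\langle x,z_h\rangle\le|z_h|\ \text{ for all }h\quad\Longrightarrow\quad x\preceq\bar\nu.
\end{equation}

Next we show that the weights of arrows are short. Put
$$
\mu_i=\max_{x\in G_i}|\hat x|,\qquad s_i=\sum_{n=i}^r\frac{\lambda_n}{\mu_n},\qquad s_{r+1}=0.
$$
Let $x\in G_i$. Then $x\in G_n$ for $n\ge i$, so (\ref{lewis}) and Lemma \ref{design} give
$$
|\hat x|^2=\sum_h\nu_h\frac{\langle\hat x,z_h\rangle^2}{|z_h|}\ge\sum_{n=i}^r\frac{24\kappa(d+1)\lambda_n}{\mu_n}\int\langle\hat x,\hat v\rangle^2d\pi_{G_n}(v)\ge24\kappa s_i|\hat x|^4.
$$
Thus $\mu_i^{-2}\ge24\kappa s_i$, and therefore
$$
\sqrt{s_i}-\sqrt{s_{i+1}}\ge\frac{s_i-s_{i+1}}{2\sqrt{s_i}}=\frac{\lambda_i}{2\mu_i\sqrt{s_i}}\ge\lambda_i\sqrt{6\kappa}.
$$
Summation gives $s_0\ge6\kappa$, whence $\mu_0\le1/(12\kappa)$. The weight of an arrow $\alpha$ of $G$ is a sum of two points of $G_0\times\{1\}$, so
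\begin{equation}\label{short}
|g(\alpha)|\le\delta:=\frac1{6\kappa}.
\end{equation}
Part (a) follows from (\ref{rho}), (\ref{criterion}), and (\ref{short}).

\medskip For (b) we can assume that $k=\dim G\ge1$. Draw $\kappa k$ arrows independently. Each time, pick an index $i$ with probability $\lambda_i$ and then an element of $B_i$ uniformly. Suppose that the vectors $u_\alpha$ drawn so far span a subspace of codimension $n$ in $\lin(G)$. Each $B_i$ has at least $n$ vectors outside this subspace, so the next draw lowers the codimension with probability $\ge n/k$. Hence the expected final codimension is at most
$$
k(1-1/k)^{\kappa k}\le de^{-\kappa}<\tfrac12.
$$
So the sample contains a basis of $G$ with probability $>\frac12$.

Let $A$ be the total weight of the sample. Its expectation is $\bar A=\kappa\sum_i\lambda_ig(B_i)$. For a unit vector $\omega\in W$, the number $\langle A-\bar A,\omega\rangle$ is a sum of independent centered random variables. By (\ref{short}) they are bounded by $b=2\delta$ in absolute value. By (\ref{short}) and (\ref{lewis}), the sum $\sigma^2$ of their variances satisfies
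$$
\sigma^2\le\kappa\sum_i\lambda_i\sum_{\alpha\in B_i}\langle g(\alpha),\omega\rangle^2\le\frac\delta3\sum_h\nu_h\frac{\langle z_h,\omega\rangle^2}{|z_h|}=\frac\delta3.
$$
Bernstein's inequality \cite[Sect.~2.8]{BLM} bounds the probability that such a sum exceeds $1$ by
$$
\exp\left(-\frac1{2\sigma^2+2b/3}\right)\le e^{-1/(2\delta)}=e^{-3\kappa}\le\frac1{8(d+1)^3}.
$$
Apply this to all the vectors $\omega=z_h/|z_h|$. By (\ref{criterion}) and (\ref{rho}), we have $A\preceq\bar A+\bar\nu=\rho$ with probability $\ge\frac78$. Hence some sample both contains a basis $E$ and has $A\preceq\rho$. Then $g(E)\preceq A\preceq\rho$.
\end{proof}

\section{Linked covers from edges}\label{covers}

In this section we assume that $\ell\ge D$, and we fix a real number $t\ge D$. Put $X=P+tH=(\ell+t)H$.

\begin{definition}\label{graph}
For $w\in X$, let $\cG(w)$ be the following graph. Its vertices are the points $y\in P\cap\ZZ^d$ with $w\in y+tH$. Two of them, $y$ and $y'$, are adjacent if there is a translate $K'$ of $(t-1)H$ with
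$$
w\in K'\subset(y+tH)\cap(y'+tH).
$$
Vertices in the same connected component are called \emph{linked at $w$}.
\end{definition}

Convex normality only asks that the graphs $\cG(w)$ be nonempty. We need more, although we do not need them to be connected. It will be enough to select an integer combination of components, of total weight one, that varies consistently with $w$.

For a list $E$ of $n\le2d$ arrows and a point $w\in X$ define
\begin{align*}
&C_E(w)=\Big\{a\in(\ell-n)H\ :\ w-a-\sum_{\alpha\in E}(2v_\alpha+u_\alpha)\in(t-n)H\Big\},\\
&Q_E(w)=C_E(w)+\sum_{\alpha\in E}[v_\alpha,v_\alpha+u_\alpha].
\end{align*}
Both sets are convex, possibly empty. For every $\theta\in[0,1]$, the vector $2v_\alpha+u_\alpha$ is the sum of the two points $v_\alpha+\theta u_\alpha$ and $v_\alpha+(1-\theta)u_\alpha$ of $H$. Hence $Q_{E'}(w)\subset Q_E(w)$ whenever $E$ is a sublist of $E'$. In particular,
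$$
Q_E(w)\subset Q_\varnothing(w)=P\cap(w-tH).
$$

\begin{lemma}\label{moves}
Any two lattice points of $Q_E(w)$ that are congruent modulo $\ZZ E$ are linked at $w$.
\end{lemma}

\begin{proof}
For $a\in C_E(w)$ and $\theta\in\RR^E$ put $y(a,\theta)=a+\sum_\alpha(v_\alpha+\theta_\alpha u_\alpha)$. Suppose first that $y=y(a,\theta)$ is a lattice point, with $\theta\in[0,1]^E$ and $\theta_\alpha=0$ for some $\alpha$. Then $y+u_\alpha\in Q_E(w)$, and $w$ lies in
$$
K'=y+v_\alpha+u_\alpha+(t-1)H.
$$
Since $v_\alpha+u_\alpha\in H$ and $v_\alpha\in H$, the set $K'$ is contained in $y+tH$ and in $y+u_\alpha+tH$. So $y$ and $y+u_\alpha$ are adjacent.

Now let $y=y(a,\theta)$ and $y'=y(a',\theta')$ be lattice points, where $\theta,\theta'\in[0,1]^E$ and $y'-y=\sum_\alpha m_\alpha u_\alpha$ with $m\in\ZZ^E$. For $s\in[0,1]$ put
$$
a(s)=(1-s)a+sa',\qquad\eta(s)=(1-s)\theta+s(\theta'-m).
$$
Then $y=y(a(s),\eta(s))$ for all $s$. Call $k\in\ZZ^E$ \emph{allowed at $s$} if $\eta(s)+k\in[0,1]^E$. The vectors allowed at a given $s$ form a product of sets, each consisting of one integer or of two consecutive integers. By the first paragraph, the corresponding points $y+\sum_\alpha k_\alpha u_\alpha$ are linked to each other. Each $k$ is allowed on a closed subinterval of $[0,1]$, and finitely many of these subintervals cover $[0,1]$. By connectedness, all the points obtained in this way are linked. For $(s,k)=(0,0)$ and $(s,k)=(1,m)$ they are $y$ and $y'$.
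\end{proof}

We now parametrize $X$ by points that come with room for a basis. Consider the second barycentric subdivision of $H$. Its vertices correspond to the nonempty chains $\fc$ of faces of $H$, and its simplices to the nested sequences of such chains. For every $\fc$, choose a vertex $v_\fc$ of the smallest face $\min\fc$. Choose also a basis $B_\fc$ of the largest face $\max\fc$, consisting of arrows that start at $v_\fc$ and containing a basis $B_\fc^G$ of every $G\in\fc$. This is possible because the edges of a face at any of its vertices span that face.

Define $q_\fc\in t\cdot\max\fc$ by the equation
$$
(q_\fc,t)=8\kappa\,g(B_\fc)+48\kappa(d+1)\,\hat o_{\max\fc}+s_\fc\,\hat v_\fc.
$$
The number $s_\fc$ is determined by the last coordinate. It is nonnegative, since $16\kappa d+48\kappa(d+1)\le D\le t$. Extend $\fc\mapsto v_\fc$ and $\fc\mapsto q_\fc$ affinely over the simplices, to maps $v:H\to H$ and $q:H\to tH$. Put
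$$
f:H\to X,\qquad f(\xi)=\ell v(\xi)+q(\xi).
$$
The map $f$ sends every face $G$ into $(\ell+t)G$, and the same is true along the linear homotopy from $f$ to multiplication by $\ell+t$. So $f:(H,\partial H)\to(X,\partial X)$ has degree one.

Let $\xi\in H$ lie in the relative interior of the simplex $\fc_0\subset\cdots\subset\fc_r$, with barycentric coordinates $\lambda_0,\ldots,\lambda_r$. We write $\fc(\xi)=\fc_0$. Every $v_{\fc_i}$ lies in $\min\fc(\xi)$, and hence so does $v(\xi)$. Call a list $E$ of arrows \emph{light at $\xi$} if
$$
g(E)\preceq\tfrac12\,(q(\xi),t).
$$
For $G\in\fc(\xi)$, apply Lemma \ref{thin} with $G_i=\max\fc_i$ and $B_i=B_{\fc_i}^G$. Since $\rho\preceq\frac12(q(\xi),t)$, we obtain:
\begin{itemize}
\item[(L1)] every single arrow of $G$ is light at $\xi$;
\item[(L2)] $G$ has a basis that is light at $\xi$ and whose arrows all start in $\min\fc(\xi)$.
\end{itemize}

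For a list $E$ of $n\le2d$ arrows, consider the zonotope
$$
Z_E(\xi)=(\ell-n)\,v(\xi)+\sum_{\alpha\in E}[v_\alpha,v_\alpha+u_\alpha].
$$
If $E$ is light at $\xi$, or is the concatenation of two light lists, then $g(E)\preceq(q(\xi),t)$. This means that $(\ell-n)v(\xi)\in C_E(f(\xi))$, and so
\begin{equation}\label{fits}
Z_E(\xi)\subset Q_E(f(\xi)).
\end{equation}

For a face $G$ of $H$, let $\Lambda_G$ be the group generated by the vectors $u_\alpha$ of all its arrows. Put $\Gamma_G=\ell v+\Lambda_G\subset\ZZ^d$, where $v$ is a vertex of $G$. Since the edge graph of $G$ is connected, $\Gamma_G$ does not depend on $v$. Clearly $\Gamma_G\subset\Gamma_{G'}$ for $G\subset G'$. For $y\in P\cap\ZZ^d$, let $H_y$ be the set of all $\xi\in H$ such that
$$
y\in\Gamma_G\cap Z_E(\xi)
$$
for some $G\in\fc(\xi)$ and some basis $E$ of $G$ that is light at $\xi$.

\begin{lemma}\label{cover}
(a) The sets $H_y$ are finite unions of polytopes. They cover $H$, and $f(H_y)\subset y+tH$.

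(b) If $\xi\in H_y\cap H_{y'}$, then $y$ and $y'$ are linked at $f(\xi)$.
\end{lemma}

\begin{proof}
(a) The points $\xi$ with $G\in\fc(\xi)$ form a subcomplex of the second barycentric subdivision. For fixed $G$ and $E$, the remaining conditions on $\xi$ are closed and piecewise linear. This proves the first claim.

Given $\xi$, take any $G\in\fc(\xi)$ and a light basis $E$ of $G$. Then $Z_E(\xi)$ is a fundamental parallelepiped for $\ZZ E$ inside $\aff(\ell G)$, so it contains a point $y\in\Gamma_G$. By (\ref{fits}), every such point lies in $P\cap(f(\xi)-tH)$. This proves the other two claims.

\medskip(b) Let $w=f(\xi)$. For $G\in\fc(\xi)$ and a light basis $E$ of $G$, put $A(G,E)=\Gamma_G\cap Q_E(w)$. By (\ref{fits}), it is enough to show that all these sets lie in one component of $\cG(w)$.

First we treat a single set. Let $y\in A(G,E)$, and let $\alpha$ be any arrow of $G$. The zonotope $Z_{E+\alpha}(\xi)$ contains a fundamental parallelepiped for $\ZZ E$ inside $\aff(\ell G)$. So it contains points
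$$
y_1\in y+\ZZ E,\qquad y_2\in y+u_\alpha+\ZZ E.
$$
By (L1) and (\ref{fits}), both lie in $Q_{E+\alpha}(w)\subset Q_E(w)$. Lemma \ref{moves} links $y$ to $y_1$ by means of $E$, and $y_1$ to $y_2$ by means of $E+\alpha$. The vectors $u_\alpha$ generate the finite group $\Lambda_G/\ZZ E$. Hence $y$ is linked to a point of $A(G,E)$ in every coset of $\ZZ E$ in $\Gamma_G$. By Lemma \ref{moves} again, all points of $A(G,E)$ are linked.

Next, let $G\subset G'$ be members of $\fc(\xi)$ with light bases $E$ and $E'$. Assume that all arrows of $E'$ start in $G$. Then $Z_{E+E'}(\xi)$ contains the parallelepiped
$$
(\ell-|E|-|E'|)\,v(\xi)+\sum_{\alpha\in E'}v_\alpha+\sum_{\alpha\in E}[v_\alpha,v_\alpha+u_\alpha]\subset\aff(\ell G),
$$
and hence a point of $\Gamma_G$. By (\ref{fits}), this point belongs to both $A(G,E)$ and $A(G',E')$.

For $G=G'$ the assumption on $E'$ is automatic, so the component containing $A(G,E)$ does not depend on $E$. For $G\ne G'$ the assumption can be met, by (L2). As $\fc(\xi)$ is a chain, the component does not depend on $G$ either.
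\end{proof}

The map $f$ need not be injective, and different preimages of $w$ may single out different components of $\cG(w)$. We deal with this by counting the preimages with signs.

\begin{corollary}\label{selection}
Let finitely many polytopes in $X$ be given. There is a triangulation of $X$ in which they are subcomplexes, together with a formal integer combination $\gamma_\Delta$ of points of $P\cap\ZZ^d$ for every $d$-simplex $\Delta$, such that:

(a) the coefficients of $\gamma_\Delta$ add up to $1$, and $\Delta\subset y+tH$ for every $y$ occurring in $\gamma_\Delta$;

(b) if $w\in\Delta\cap\Delta'$, then $\gamma_\Delta$ and $\gamma_{\Delta'}$ have the same sum of coefficients on each component of $\cG(w)$.
\end{corollary}

\begin{proof}
Triangulate $H$ and $X$ so that the piecewise linear map $f$ is simplicial, and so that the sets $H_y$ and the given polytopes are subcomplexes; see \cite[Chap.~2]{RS}. For every $d$-simplex $\sigma\subset H$ choose $y(\sigma)$ with $\sigma\subset H_{y(\sigma)}$. Put
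$$
\gamma_\Delta=\sum_{f(\sigma)=\Delta}\pm\,[y(\sigma)],
$$
where the sign records whether $f$ preserves the orientation of $\sigma$. Part (a) holds by Lemma \ref{cover}(a) and because $f$ has degree one.

For (b), let $\Omega$ run over the components of $\cG(w)$, and put
$$
F_\Omega=f^{-1}(w)\cap\bigcup_{y\in\Omega}H_y.
$$
By Lemma \ref{cover}, these compact sets partition $f^{-1}(w)$, and $F_\Omega\cap H_y=\varnothing$ for $y\notin\Omega$. Choose disjoint neighborhoods $U_\Omega$ of the $F_\Omega$, open in $H$, with $U_\Omega\cap H_y=\varnothing$ for $y\notin\Omega$. Then choose an open ball $N$ around $w$ with $f^{-1}(N)\subset\bigcup_\Omega U_\Omega$.

The set $N'=N\cap\inte(X)$ is connected, and $f^{-1}(N')\subset\inte(H)$. So $f$ restricts to a proper map $U_\Omega\cap f^{-1}(N')\to N'$ between open subsets of $\RR^d$, which has a well defined degree. Computed over a point of $N\cap\inte(\Delta)$, this degree is the sum of the coefficients of $\gamma_\Delta$ on $\Omega$. The same computation applies to $\Delta'$.
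\end{proof}

\section{A recursion rule for $\HCN$}\label{recursion}

\begin{lemma}\label{generation}
Assume that $\ell\ge D$ and that $P$ satisfies $\HCN(j,t_0)$. If $K$ is a translate of $tH$ with $t\ge\max(D,t_0+1)$, then
$$
\cZ_j(K+P)=\sum_{y\in P\cap\ZZ^d}\cZ_j(K+y).
$$
\end{lemma}

\begin{proof}
Write $K=x_0+tH$ and translate the objects of Section \ref{covers} by $x_0$. Thus $X=K+P$, and the vertices of $\cG(w)$ are the points $y$ with $w\in K+y$. Let $\cZ$ be the right hand side of the asserted equality, and let $c\in\cZ_j(X)$.

Take the triangulation from Corollary \ref{selection}, with the sets $\supp(e)\cap X$ as the given polytopes. Let $c_w$ and $c_\varepsilon$ be the chains from Lemma \ref{skeleton}. For each vertex or edge $\tau$, choose a $d$-simplex $\Delta\supset\tau$ and put $\gamma_\tau=\gamma_\Delta$.

Suppose that $K+y$ contains an endpoint of the edge $\varepsilon$. Then the $(j-1)$-cycle $c_\varepsilon$ lies in $\cC_j(K+y)$. By Definition \ref{defhcn}(ii), we can fix a $j$-chain
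$$
b_\varepsilon(y)\in\cC_j(K+y),\qquad\partial b_\varepsilon(y)=c_\varepsilon.
$$
We extend $b_\varepsilon$ linearly to formal combinations of such points $y$.

Let $w$ be an endpoint of $\varepsilon$. Let $y$ and $y'$ be adjacent in $\cG(w)$, with $K'$ as in Definition \ref{graph}. Since $w\in K'$ and $t-1\ge t_0$, there is a chain $b'\in\cC_j(K')$ with $\partial b'=c_\varepsilon$. Then
$$
b_\varepsilon(y)-b'\in\cZ_j(K+y),\qquad b_\varepsilon(y')-b'\in\cZ_j(K+y').
$$
So the class of $b_\varepsilon(y)$ modulo $\cZ$ depends only on the component of $y$ in $\cG(w)$. By Corollary \ref{selection}(b),
\begin{equation}\label{same}
b_\varepsilon(\gamma_w)\equiv b_\varepsilon(\gamma_\varepsilon)\pmod\cZ.
\end{equation}

For every vertex $y$ of $\cG(w)$, the chain $c_w-\sum_\varepsilon[\varepsilon:w]\,b_\varepsilon(y)$ is a cycle of $\cC_j(K+y)$. Combine these cycles with the coefficients of $\gamma_w$, which add up to $1$. In view of (\ref{same}), we get
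$$
c_w\equiv\sum_\varepsilon[\varepsilon:w]\,b_\varepsilon(\gamma_\varepsilon)\pmod\cZ.
$$
Now sum over $w$. Each edge appears twice, with opposite signs, so $c\in\cZ$.
\end{proof}

\begin{corollary}\label{allj}
If $j\ge1$ and $\ell\ge D+j-1$, then $P$ satisfies $\HCN(j,D+j-1)$.
\end{corollary}

\begin{proof}
Put $t_0=0$ and $t_j=D+j-1$ for $j\ge1$. We show that $\HCN(j,t_j)$ implies $\HCN(j+1,t_{j+1})$ whenever $\ell\ge t_{j+1}$. Let $K$ be a translate of $tH$.

The polytope $K+P$ is a translate of $(t+\ell)H$, and $t+\ell\ge t_j$. So, for $i\le j-1$, the two neighbors of $\Ho_i(\cC_{j+1}(K))$ in (\ref{les}) vanish. This gives condition (i).

Now let $i=j$ and $t\ge t_{j+1}$. The first map in (\ref{les}) is surjective by Lemma \ref{generation}, and the last term vanishes by $\HCN(j,t_j)$. This gives condition (ii).
\end{proof}

\section{Proof of the main result}\label{proofs}

\subsection{Proof of Theorem \ref{main}}
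We have $\ell\ge D+p$. The passage from tensor powers of the kernel bundle to syzygies is well known; for arbitrary characteristic see \cite[Sect.~4]{caucci}. We give the short argument in our notation.

The space $\cZ_j(mP)$ consists of the elements of $V^{\otimes j}\otimes R_m$ that are killed by each of the $j$ multiplication maps to $V^{\otimes(j-1)}\otimes R_{m+1}$. Therefore
$$
M^j=\bigoplus_{m\ge1}\cZ_j(mP)
$$
is a graded $S$-submodule of $V^{\otimes j}\otimes R$, where $S$ acts on the last factor. We have $M^0=R_{\ge1}$, and $M^{j+1}$ is the kernel of the multiplication map $V\otimes M^j\to M^j(1)$.

Let $j\le p$ and $m\ge1$. Corollary \ref{allj} gives $\Ho_j(\cC_{j+1}(mP))=0$. By (\ref{les}), the multiplication $V\otimes M^j_m\to M^j_{m+1}$ is then surjective. So there is an exact sequence
\begin{equation}\label{modules}
0\to M^{j+1}\to V\otimes M^j\to\widetilde M^j\to0,
\end{equation}
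where $\widetilde M^j\subset M^j(1)$ is the part of positive degree.

Write $\Tor_a(-)$ for $\Tor_a^S(-,\kk)$. We claim that
$$
\Tor_a(M^j)_{a+m}=0\qquad\text{for }a+j\le p\text{ and }m\ge2.
$$
We use induction on $a$, the case $a=-1$ being trivial. Consider the maps
$$
V\otimes\Tor_a(M^j)_{a+m-1}\longrightarrow\Tor_a(\widetilde M^j)_{a+m-1}\longrightarrow\Tor_a(M^j)_{a+m}.
$$
By (\ref{modules}), the cokernel of the first map embeds in $\Tor_{a-1}(M^{j+1})_{a-1+m}$, which is zero by induction. The second map is also surjective. Indeed, $M^j(1)/\widetilde M^j$ is concentrated in degree $0$, so its $\Tor_a$ is concentrated in degree $a<a+m-1$. But the composite is the action of $V$ on $\Tor_a(M^j)$, which is zero. This proves the claim.

Finally, $R/M^0=\kk$, and $\Tor_a(\kk)$ is concentrated in degree $a$. So the claim for $j=0$ gives $\Tor_a(R)_{a+m}=0$ for $a\le p$ and $m\ge2$.\qed

\subsection{Proof of Proposition \ref{example}}
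Divide the standard basis $e_1,\ldots,e_{4n}$ of $\RR^{4n}$ into $n$ blocks of four vectors. Let $m_i$ be half the sum of the vectors in the $i$th block, and put
$$
\Lambda=\ZZ^{4n}+\ZZ m_1+\cdots+\ZZ m_n.
$$
Let $P$ be the simplex with vertices $ne_1,\ldots,ne_{4n}$, regarded as a lattice polytope for the affine lattice of points of $\Lambda$ with coordinate sum $n$. The vectors $e_a-e_b$ are primitive in $\Lambda$, so all edges have lattice length $n$. The lattice points $(n-1)e_1+e_a$ and $(n-2)e_1+m_i$ of $P$ generate the affine lattice.

By symmetry it suffices to examine the corner cone at $ne_1$, where $e_1$ belongs to the first block. Deleting the first coordinate identifies this cone with the positive orthant of $\RR^{4n-1}$, and the primitive generators of its rays with the unit vectors. Every lattice point of the cone is a sum of unit vectors and of images of the $m_i$. These have heights $1$, $\frac32$ (for $i=1$), and $2$ (for $i>1$).

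The point $z=m_1+\cdots+m_n$ is a lattice point of $2P$, and all its coordinates equal $\frac12$. Suppose that $z=y+y'$ with lattice points $y,y'\in P$. Then the coordinates of $y$ lie in $[0,\frac12]$, so $y$ is a sum of distinct vectors $m_i$. Its coordinate sum is therefore even, whereas $n$ is odd. Hence $P$ is not normal.\qed

\begin{remark}\label{final}
(a) Theorem \ref{main} also gives a numerical criterion for adjoint bundles. Let $X$ be a projective Gorenstein toric variety of dimension $d$. Let $\mathcal B$ be a line bundle of degree $\ge b$ on every invariant curve, where $b=p+D+d+1$. By Fujino's theorem \cite[Corollary 0.2]{fujino}, the $\mathbb Q$-divisor $K_X+\frac{d+1}b\mathcal B$ is nef. Hence $K_X+\mathcal B$ has degree $\ge p+D$ on every invariant curve, and so it has property $N_p$.

(b) We have not optimized the constant $64$, and for $p=0$ and small $d$ the bound of \cite{HH} is better. The logarithm comes entirely from Lemma \ref{thin}. If that lemma held with $\kappa$ replaced by an absolute constant, the rest of the proof would give the threshold $p+O(d)$. We do not know whether $\E(P)\ge p+d-1$ suffices in general, as it does for dilates.

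(c) The simplices in Proposition \ref{example} are singular. Oda's question, whether all smooth polytopes are normal, is not settled by anything above.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BL} P.~Bangere and J.~Lacini, \emph{Syzygies of adjoint linear series on projective varieties}, arXiv:2302.02517.

\bibitem{BLM} S.~Boucheron, G.~Lugosi, and P.~Massart, \emph{Concentration inequalities}, Oxford University Press, 2013.

\bibitem{BGT} W.~Bruns, J.~Gubeladze, and N.~V. Trung, \emph{Normal polytopes, triangulations, and Koszul algebras}, J. Reine Angew. Math. \textbf{485} (1997), 123--160.

\bibitem{caucci} F.~Caucci, \emph{The basepoint-freeness threshold and syzygies of abelian varieties}, Algebra Number Theory \textbf{14} (2020), 947--960.

\bibitem{CP} M.~B. Cohen and R.~Peng, \emph{$\ell_p$ row sampling by Lewis weights}, Proc. 47th ACM Symposium on Theory of Computing (2015), 183--192.

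\bibitem{CHHH} D.~A. Cox, C.~Haase, T.~Hibi, and A.~Higashitani, \emph{Integer decomposition property of dilated polytopes}, Electron. J. Combin. \textbf{21} (2014), no.~4, P4.28.

\bibitem{EL} L.~Ein and R.~Lazarsfeld, \emph{Syzygies and Koszul cohomology of smooth projective varieties of arbitrary dimension}, Invent. Math. \textbf{111} (1993), 51--67.

\bibitem{EW} G.~Ewald and U.~Wessels, \emph{On the ampleness of invertible sheaves in complete projective toric varieties}, Results Math. \textbf{19} (1991), 275--278.

\bibitem{fujino} O.~Fujino, \emph{Notes on toric varieties from Mori theoretic viewpoint}, Tohoku Math. J. \textbf{55} (2003), 551--564.

\bibitem{green} M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984), 125--171.

\bibitem{gub} J.~Gubeladze, \emph{Convex normality of rational polytopes with long edges}, Adv. Math. \textbf{230} (2012), 372--389; arXiv:0912.1068.

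\bibitem{mfo} C.~Haase, T.~Hibi, and D.~Maclagan (organizers), \emph{Mini-Workshop: Projective normality of smooth toric varieties}, Oberwolfach Report 39/2007.

\bibitem{HH} C.~Haase and J.~Hofmann, \emph{Convex-normal (pairs of) polytopes}, Canad. Math. Bull. \textbf{60} (2017), 510--521; arXiv:1410.6430.

\bibitem{HSS} M.~Hering, H.~Schenck, and G.~G. Smith, \emph{Syzygies, multigraded regularity and toric varieties}, Compos. Math. \textbf{142} (2006), 1499--1506.

\bibitem{karger} D.~R. Karger, \emph{Random sampling and greedy sparsification for matroid optimization problems}, Math. Programming \textbf{82} (1998), 41--81.

\bibitem{KW} J.~Kiefer and J.~Wolfowitz, \emph{The equivalence of two extremum problems}, Canad. J. Math. \textbf{12} (1960), 363--366.

\bibitem{lewis} D.~R. Lewis, \emph{Finite dimensional subspaces of $L_p$}, Studia Math. \textbf{63} (1978), 207--212.

\bibitem{OP} G.~Ottaviani and R.~Paoletti, \emph{Syzygies of Veronese embeddings}, Compositio Math. \textbf{125} (2001), 31--37.

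\bibitem{PP} G.~Pareschi and M.~Popa, \emph{Regularity on abelian varieties I}, J. Amer. Math. Soc. \textbf{16} (2003), 285--302.

\bibitem{RS} C.~P. Rourke and B.~J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{schenck} H.~Schenck, \emph{Lattice polygons and Green's theorem}, Proc. Amer. Math. Soc. \textbf{132} (2004), 3509--3512.

\bibitem{talagrand} M.~Talagrand, \emph{Embedding subspaces of $L_1$ into $\ell_1^N$}, Proc. Amer. Math. Soc. \textbf{108} (1990), 363--369.

\end{thebibliography}

\end{document}
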